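# The law of the iterated logarithm for random multiplicative functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M(x)$ be the summatory function of a Rademacher or Steinhaus random multiplicative function. We prove that $\limsup |M(x)|/(\sqrt x(\log\log x)^{1/4})$ is almost surely finite and positive, and we identify it in terms of the total mass of a critical multiplicative chaos. More precisely, we prove an almost sure asymptotic formula for the running maximum of $M(x)/\sqrt x$.

## 1. Introduction

Let the variables $f(p)$, for $p$ prime, be independent and uniformly distributed on a set $\mathbb U$. We consider two models.

* *Rademacher:* $\mathbb U=\{\pm1\}$, $f(d)=\prod_{p\mid d}f(p)$ for squarefree $d$, and $f(d)=0$ otherwise. Put $\kappa=2$.
* *Steinhaus:* $\mathbb U$ is the unit circle and $f$ is completely multiplicative. Put $\kappa=1$.

Let $P(d)$ be the largest prime factor of $d$, and put
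$$M(x)=\sum_{d\le x}f(d),\qquad F_y(s)=\sum_{P(d)\le y}f(d)d^{-s}.$$

For Dirichlet series with independent signs, Aymone, Frómeta and Misturini [AFM] proved an exact law of the iterated logarithm. For multiplicative signs, which model the Möbius function, the problem of finding such a law for $M(x)$ goes back to Wintner [Wi] and Erdős [Er].

**Previous results.** Harper [H2] proved that, for every deterministic $\psi(x)\to\infty$, almost surely
$$|M(x)|\ge \sqrt x(\log\log x)^{1/4}/\psi(x)\quad\text{for arbitrarily large }x. \tag{1.1}$$
After work of Halász, Basquin, Lau–Tenenbaum–Wu [LTW] and Caich [Ca], the exponent $1/4$ was shown to be sharp by Durkan and Pearce-Crump [DPC] and by Verreault [Ve]. Verreault's bound, of which a slight refinement is announced in [DPC], gives
$$M(x)\ll\sqrt x(\log\log x)^{1/4}(\log\log\log x)^{1+\varepsilon}. \tag{1.2}$$
For the Steinhaus model, he conjectured a law of the iterated logarithm with a random amplitude determined by critical chaos [Ve, Conjecture 1.4].

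For the Rademacher model, Buraczewski and Iksanov [BI] proved a law normalized by the random quadratic variation. They also showed that the limsup in (1.4) below is either almost surely infinite, or finite, positive and nonconstant. They left open which alternative holds.

**Theorem 1.** *In both models, as $y\to\infty$ along the sequence $\exp(e^n)$,*
$$\frac{\sqrt{\log\log y}}{2\pi}\prod_{p\le y}\Big(1-\frac1p\Big)\int_{\mathbb R}\frac{|F_y(\frac12+it)|^2}{\frac14+t^2}\,dt\longrightarrow V \tag{1.3}$$
*in probability, where $0<V<\infty$ almost surely. Almost surely,*
$$\limsup_{x\to\infty}\frac{|M(x)|}{\sqrt x(\log\log x)^{1/4}}=\sqrt{\kappa V}. \tag{1.4}$$
*More precisely, almost surely, for every $\zeta\in\mathbb U$, as $X\to\infty$,*
$$\sup_{1\le x\le X}\frac{\operatorname{Re}(\zeta M(x))}{\sqrt x}\sim\sup_{1\le x\le X}\frac{|M(x)|}{\sqrt x}\sim\sqrt{\kappa V}\,(\log\log X)^{1/4}. \tag{1.5}$$

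This removes the unbounded factors from (1.1) and (1.2), decides the alternative in [BI], and establishes a law of the kind Verreault conjectured. In the Steinhaus model, (1.3) is due to Gorodetsky and Wong [GW], and $V$ is the random variance in their limit theorem for $M(x)$. Statements (1.4) and (1.5) are new in both models.

**The idea.** The conditional variance of $M(x)/\sqrt x$ is governed by a martingale $W_n$, with $n\approx\log\log x$, and (1.3) says that $\sqrt nW_n\to V$ in probability. For branching random walks, the analogous quantity has infinite limsup [AS]. One therefore expects any argument that bounds the whole variance to lose an unbounded factor.

We prove that *almost sure* convergence holds once a few short intervals of frequencies $t$ are deleted (Theorem 2). The deleted frequencies may carry most of the variance. However, each short interval contributes a function with slowly varying modulus, which has too few independent chances to be large (Lemma 5).

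We borrow several techniques: barrier arguments [H1, AS, BM], freezing coefficients on thin blocks of primes [GW, BI], conditional high moments on such blocks [DPC], and nested selection of points [BI]. Harper's bound (1.1) is used only to show that $V>0$.

## 2. Notation and tools

Write $\hat a(t)=\int a(v)e^{-itv}dv$, and similarly for measures. The norms $\|\cdot\|_2$ and $\|\cdot\|_\infty$ are taken on $\mathbb R$, while $\|Z\|_{(r)}=(\mathbb E|Z|^r)^{1/r}$. Put
$$S(v)=e^{-v/2}M(e^v),\qquad S_z(v)=e^{-v/2}\sum_{d\le e^v,\ P(d)\le z}f(d).$$
Then $\hat S_z(t)=F_z(\frac12+it)/(\frac12+it)$. Let $e_p(t)$ be the Euler factor of $F_z(\frac12+it)$ at $p$.

**Eventually** means almost surely for all sufficiently large values of the running index, simultaneously for all other variables in their stated ranges. If $\mathbb P(A_n\mid\mathcal G_n)\le \epsilon_n$ eventually, with $\epsilon_n$ deterministic and summable, then eventually $A_n$ fails. So, when bounding a conditional probability, we may assume any property that holds eventually and is measurable for the conditioning. We use this form of Borel–Cantelli, and Markov's inequality, without further comment.

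We need the following standard results.

**(T1) Primes.** If $g$ is integrable with total variation $\mathrm{TV}(g)$, the prime number theorem gives
$$\sum_{z<p\le z'}\frac{g(\log p)}p=\int_{\log z}^{\log z'}g(w)\frac{dw}w+O\big(e^{-c\sqrt{\log z}}\,\mathrm{TV}(g)\big).$$
In particular, if $a$ is supported in $[-\log z,\log z]$, then
$$\sum_{p>z}\frac{|\hat a(\pm\log p)|^2}p\ll\frac{\|a\|_2^2}{\log z}. \tag{2.1}$$

**(T2) Smooth and rough numbers.** By orthogonality and [Te, Theorem III.5.1], $\mathbb E|S_z(v)|^2\ll e^{-v/(2\log z)}$. By the fundamental lemma of the sieve [HR, Theorem 2.5], an interval of length $H$ contains $(1+o(1))H\prod_{p\le y}(1-1/p)$ integers with no prime factor $\le y$, as $\log H/\log y\to\infty$.

**(T3) Hypercontractivity** (Bonami; see [H3]). For integers $r\ge1$,
$$\Big\|\sum a_df(d)\Big\|_{(2r)}^2\le\sum\tau_{2r-1}(d)|a_d|^2,$$
where $\tau_k$ is the $k$-fold divisor function.

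**(T4) Martingale tails.** If each $b_p$ is determined by the values of $f$ at primes below $p$, the exponential supermartingale gives
$$\mathbb P\Big(\operatorname{Re}\sum f(p)b_p\ge\lambda,\ \sum|b_p|^2\le q\Big)\le e^{-\lambda^2/(\kappa q)}.$$
For complex martingale differences with $|d_p|\le |b_p|$, it gives
$$\mathbb P\Big(\Big|\sum d_p\Big|\ge\lambda,\ \sum|b_p|^2\le q\Big)\le4e^{-\lambda^2/(4q)}.$$

**(T5) Concentration** [BBLM, Theorem 2]. Let $Z$ be a function of finitely many $f(p)$. Let $\Gamma=\sum_p\sup|Z-Z^{(p)}|^2$, where $Z^{(p)}$ is obtained by changing $f(p)$ and the supremum is over the new value. Then
$$\|Z-\mathbb EZ\|_{(r)}\le C\sqrt r\,\|\Gamma^{1/2}\|_{(r)}\qquad(r\ge2).$$
In particular, if always $\Gamma\le q$, then $Z-\mathbb EZ$ is subgaussian with variance parameter $O(q)$.

## 3. Almost sure structure of the Euler product

Let $y_k=\exp(e^k)$ and $\mathcal F_k=\sigma(f(p):p\le y_k)$. Put $c_k=\prod_{p\le y_k}(1-1/p)$ in the Steinhaus model and $c_k=\frac6{\pi^2}\prod_{p\le y_k}(1+1/p)^{-1}$ in the Rademacher model. In both, $c_k\sim\prod_{p\le y_k}(1-1/p)\asymp e^{-k}$. Define
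$$\rho_k(t)=\frac{c_k}{2\pi}|\hat S_{y_k}(t)|^2,\qquad \mu_k=\rho_k\,dt,\qquad W_k=\mu_k(\mathbb R)=c_k\|S_{y_k}\|_2^2 .$$
For each $t$, $\rho_k(t)$ is a positive martingale with mean $\ll(1+t^2)^{-1}$.

A *cell of level $k$* is an interval $[ie^{-k},(i+1)e^{-k}]$ with $i\in\mathbb Z$. Put $\Sigma_k=\sum_I\sup_Ie^{-k}\rho_k$, summed over these cells.

**Theorem 2.** *There is a finite random variable $V\ge0$ such that $\sqrt nW_n\to V$ in probability. There are $\mathcal F_n$-measurable symmetric sets $\mathcal E_n\subset\mathbb R$ and measures $0\le\nu_n\le\mu_n$ such that eventually:*

**(a)** $W_n\le\Sigma_n\le n^{-1/2+o(1)}$.

**(b)** *$\mathcal E_n$ is a union of at most $n^{0.67}$ intervals of length at most $\exp(-n+n^{1/6})$, and $e^{-n}\rho_n\le2/n$ outside $\mathcal E_n$.*

**(c)** *Both $\sqrt n\,\mu_n(\mathbb R\setminus\mathcal E_n)$ and $\sqrt n\,\nu_n(\mathbb R)$ equal $V+O(n^{-1/20})$.*

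**(d)** *$|\hat\nu_n(h)|\le n^{-3}$ for $e^{\sqrt n}\le|h|\le e^{2n}$, and $\nu_n(I)\ll n^{-3}$ for every interval $I$ of length $e^{-n/2}$.*

*Proof.* Throughout, $N$ runs over powers of $2$, and $R=\{t:N^{-10}\le|t|\le N^{10}\}$. Put
$$H_k(t)=k-\log\rho_k(t),\qquad Y_k(t)=\log\frac{\rho_k(t)}{\rho_{k-1}(t)},$$
so that $H_k-H_{k-1}=1-Y_k$. We have
$$\mu_n(R^c)\le N^{-8}\quad(n\le2N),\qquad \mu_k(R\cap\{H_k>2k\})\le2N^{10}e^{-k}. \tag{3.1}$$
The first bound holds eventually, because $\mathbb E\mu_n(R^c)\ll N^{-10}$. The second always holds.

**Step 1: the tilted walk.** Write $1+\xi_p=|e_p(t)|^2/\mathbb E|e_p(t)|^2$. Let $\mathbb Q_t$ be the law under which the $f(p)$ are independent with densities $1+\xi_p$. For $k\le n$ and $\mathcal F_n$-measurable $A(t)\ge0$,
$$\mathbb E\Big[\int A\,d\mu_n\,\Big|\,\mathcal F_k\Big]=\int\mathbb Q_t[A(t)\mid\mathcal F_k]\,\mu_k(dt). \tag{3.2}$$

We have $\mathbb E\xi_p=0$ and $\xi_p\ll p^{-1/2}$. Hence, up to errors $O(p^{-3/2})$, the variable $\log(1+\xi_p)$ has $\mathbb Q_t$-mean $\frac12\mathbb E\xi_p^2$ and $\mathbb Q_t$-variance $\mathbb E\xi_p^2$. Up to the same error, $\mathbb E\xi_p^2$ is $2/p$ in the Steinhaus model and $(2+2\cos(2t\log p))/p$ in the Rademacher model.

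Let $t\in R$ and $\log^2N\le k\le2N$. By (T1), the sum of $\mathbb E\xi_p^2$ over $y_{k-1}<p\le y_k$ is $2+O(N^{-100})$. By the $L^1$ Berry–Esseen theorem, the independent increments $1-Y_k$ can be coupled with independent $N(0,2)$ variables, with mean absolute error $O(N^{-100})$ each. In particular,
$$\mathbb Q_t(Y_k>\Lambda-1)\ll N^{-100},\qquad \Lambda:=(\log N)^{2/3}. \tag{3.3}$$

Interpolate the Gaussian walk by a Brownian motion. Outside an event of probability $O(N^{-90})$, the two walks differ by at most $1$, and the Brownian motion oscillates by at most $\log N$ on each unit interval. Let $\Phi_l(v)=\mathbb P(|N(0,2l)|<v)$. This function vanishes for $v\le0$ and has Lipschitz constant $(\pi l)^{-1/2}$. The reflection principle gives
$$\mathbb Q_t\Big(\min_{k\le j\le n}(v+H_j-H_k)>B\Big)=\Phi_{n-k}(v)+O\Big(\frac{\log N}{\sqrt{n-k}}\Big), \tag{3.4}$$
uniformly for $t\in R$, $v\in\mathbb R$, $|B|\le20\log N$ and $\log^2N\le k<n\le2N$.

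**Step 2: proof of (a).** Apply (T2) to the range $v>e^k\log^2k$. Eventually,
$$c_k\int v^2|S_{y_k}(v)|^2dv\le e^{2k}(W_k\log^4k+k^{-10}).$$
By Plancherel and Cauchy–Schwarz,
$$W_k\le\Sigma_k\le W_k+e^{-k}\int|\rho_k'|\ll W_k\log^2k+k^{-10}. \tag{3.5}$$
The positive martingale $W_k$ is almost surely bounded, and $e^{-H_k}\le\Sigma_k$. So eventually $H_k(t)>-\log k$ for all $t$.

Take $k=\lceil\log^2N\rceil$. By (3.1), (3.2) and (3.4),
$$\mathbb E\,\mu_N\Big(R\cap\Big\{\min_{k\le j\le N}H_j>-\log N\Big\}\Big)\ll N^{-1/2}\log^2N.$$
Since $\sum_N(\log N)^{-2}<\infty$, eventually $W_N\ll N^{-1/2}\log^4N$. By the maximal inequality conditional on $\mathcal F_N$, eventually $\sup_{n\ge N}W_n\le W_N\log^2N$. Now (3.5) proves (a), and shows that eventually
$$\inf_tH_k(t)>0,\qquad \int|\rho_k'|\le e^k. \tag{3.6}$$

**Step 3: concentration with a soft barrier.** Let $K=\lceil N^{1/4}\rceil$, $N\le n\le2N$, $b\in\{3/4,10\}$ and $B=b\log N$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\phi(v)=\exp(-e^{100(B-v)})$ and
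$$A_k(t)=1_R(t)\prod_{j=K}^k\phi(H_j)\prod_{j=K+1}^k\chi(\Lambda-Y_j),\qquad \nu=\nu^b_{N,n}=A_n\mu_n.$$
For $K\le k\le n$ and $t\in R$, define
$$\psi_k(t,v)=\mathbb Q_t\Big[\prod_{j=k}^n\phi(v+H_j-H_k)\prod_{j=k+1}^n\chi(\Lambda-Y_j)\Big].$$
We have $\phi(v)\ge1-N^{-25}$ for $v\ge B+\frac14\log N$, and $\phi(v)\le e^{-N}$ for $v\le B-\log N$. Thus (3.3) and (3.4) give
$$\psi_k(t,v)=\Phi_{n-k}(v)+O\big(\log N/\sqrt{n-k}\big)\qquad(k<n). \tag{3.7}$$
The first product in $\psi_k$ has the form $\exp(-\Upsilon e^{-100v})$, with $\Upsilon>0$ independent of $v$. Its first two derivatives in $v$ are bounded by a constant times its value at $v+1$. Therefore
$$|\partial_v^i\psi_k(t,v)|\ll\min\Big(1,\frac{v_++\log N}{\sqrt{n-k+1}}\Big)\qquad(i=0,1,2). \tag{3.8}$$

Let $Z_k(h)=\mathbb E[\hat\nu(h)\mid\mathcal F_k]$. For $K<k\le n$, (3.2) gives
$$Z_k(h)=\int e^{-ith}\rho_{k-1}A_{k-1}\,g(t,Y_k(t))\,dt,$$
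where
$$g(t,x)=e^x\chi(\Lambda-x)\,\psi_k(t,H_{k-1}(t)+1-x).$$
By (3.8), uniformly in $x$,
$$|\partial_xg|\ll e^\Lambda\frac{(H_{k-1})_++\log N}{\sqrt{n-k+1}},\qquad|\partial_x^2g|\ll e^\Lambda.$$

Condition on $\mathcal F_{k-1}$. Changing one $f(p)$ with $y_{k-1}<p\le y_k$ changes $Y_k(t)$ by $2\operatorname{Re}(wp^{-1/2-it})+O(1/p)$, where $|w|\le2$. So it changes $Z_k(h)$ by
$$\ll p^{-1/2}\big(|\hat a(\log p)|+|\hat a(-\log p)|\big)+e^\Lambda W_{k-1}/p,$$
where $a(t)=e^{-ith}\rho_{k-1}A_{k-1}\partial_xg(t,Y_k(t))$ is supported in $R$ and is the same for every $p$.

Now $A_{k-1}\le\phi(H_{k-1})$, $e^{-k}\rho_{k-1}\le e^{-H_{k-1}}$, and
$$\sup_v e^{-v}\phi(v)(v_++\log N)^2\ll N^{-b}\log^2N.$$
By (2.1), the quantity $\Gamma$ of (T5) therefore satisfies
$$\Gamma\ll e^{2\Lambda}\Big(\frac{N^{-b}W_{k-1}\log^2N}{n-k+1}+\frac{W_{k-1}^2}{y_{k-1}}\Big).$$

Multiply each increment $Z_k-Z_{k-1}$ by the indicator of $\{W_{k-1}\le N^{0.01}k^{-1/2}\}$. By (a), this eventually changes nothing. The modified increments are conditionally subgaussian, with total variance parameter
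$$\ll N^{-b+0.02}\sum_{k\le n}\frac{k^{-1/2}}{n-k+1}\ll N^{-b-0.47}.$$
Consequently, eventually,
$$|\hat\nu(0)-Z_K(0)|\le N^{-0.6}\quad\text{for both values of }b, \tag{3.9}$$
$$\sup_{|h|\le e^{4N}}|\hat\nu(h)-Z_K(h)|\le2N^{-4}\quad\text{for }b=10. \tag{3.10}$$
For (3.10), take a union bound over $h\in N^{-20}\mathbb Z$ in this range. Each deviation of size $N^{-4}$ has probability $O(e^{-N^2})$, and the difference has Lipschitz constant at most $N^{10}(W_n+W_K)$.

It remains to evaluate
$$Z_K(h)=\int_Re^{-ith}\psi_K(t,H_K(t))\rho_K(t)\,dt.$$
Define $\bar\psi(v)$ like $\psi_K(t,v)$, but with exactly Gaussian increments. The product defining $\psi_K$ is $O(N)$-Lipschitz in each increment, so Step 1 gives $\psi_K(t,v)=\bar\psi(v)+O(N^{-10})$. Also $\bar\psi,\bar\psi'\ll1$, whence $|(\rho_K\bar\psi(H_K))'|\ll|\rho_K'|$. Integration by parts and (3.6) give
$$Z_K(h)\ll e^K/|h|+N^{-10}.$$
Set $\nu_n=\nu^{10}_{N,n}$ for $N\le n<2N$. The first part of (d) now follows from (3.10). The second follows from the first and the Fejér kernel bound $\nu_n(I)\ll|I|\int_{|h|\le1/|I|}|\hat\nu_n(h)|\,dh$.

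For $h=0$, put
$$V_N=\pi^{-1/2}\int_R\min((H_K)_+,2K)\,d\mu_K.$$
By (a), $W_K\le N^{-1/8+o(1)}$ and $V_N\le N^{1/8+o(1)}$. For $v\le2K$ we have $\Phi_{n-K}(v)=v_+(\pi n)^{-1/2}(1+O(N^{-1/2}))$. Thus (3.1), (3.7) and (3.9) give, eventually,
$$\sqrt n\,\nu^b_{N,n}(\mathbb R)=V_N+O(N^{-1/10}). \tag{3.11}$$
Since $\nu^b_{N,n}\le\mu_n$, it follows that $V_N\le N^{o(1)}$. Finally, (3.3) and the lower bound for $\phi$ show that eventually
$$\mu_n\Big(R\cap\Big\{\min_{K\le j\le n}H_j>\log N\Big\}\Big)\le\nu^{3/4}_{N,n}(\mathbb R)+N^{-8}. \tag{3.12}$$

**Step 4: the limit $V$.** Subtract two instances of (3.4). Given $\mathcal F_K$, the set
$$\Big\{t\in R:0<\min_{K\le j\le n}H_j\le\log N\Big\}$$
then has expected $\mu_n$-measure $\ll W_KN^{-1/2}\log N\le N^{-5/8+o(1)}$. Combine this with (3.1), (3.6), (3.11) and (3.12). For every deterministic choice $n=n(N)\in[N,2N]$, eventually
$$\sqrt nW_n=V_N+O(N^{-1/10}).$$
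The choices $n(N)=N$ and $n(N)=2N$ give $V_{2N}-V_N\ll N^{-1/10}$. Hence $V_N=V+O(N^{-1/10})$ for some finite $V\ge0$. Every subsequence of $\sqrt nW_n$ has a further subsequence converging almost surely to $V$, which proves convergence in probability.

**Step 5: the exceptional set.** Let $m=\lfloor N^{1/6}\rfloor$ and $N\le n<2N$. Take all cells $I$ of levels $k\in[n-m,n]$ with $\sup_Ie^{-H_k}\ge1/N$. Let $\mathcal E_n$ be the union of these cells and their reflections. Each level contributes at most $2N\Sigma_k\le N^{1/2+o(1)}$ intervals, which proves (b).

Let $\sigma(t)$ be the first $k\ge K$ with $H_k(t)\le\log N$. For $N\le n\le2N$, put
$$O_n=\{t\in R:\ \sigma\le n-m,\ \ H_j>0\text{ for }K\le j\le\max(N,\sigma+m)\}.$$
These sets are adapted and increasing, so $\mu_n(O_n)$ is a submartingale.

If $t\in O_{2N}$ and $\sigma\le N$, then $0<\min_{K\le j\le N}H_j\le\log N$. If $t\in O_{2N}$ and $\sigma>N$, the walk stays positive up to time $N$, and later stays positive for $m$ steps starting from a height at most $\log N$. By (3.4) and the strong Markov property,
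$$\mathbb Q_t(t\in O_{2N}\mid\mathcal F_K)\ll\frac{\log N}{\sqrt N}+\Phi_{N-K}(H_K)\frac{\log N}{\sqrt m}.$$
Integrating against $\mu_K$, and using $W_K\le N^{-1/8+o(1)}$ and $V_N\le N^{o(1)}$, we obtain
$$\mathbb E[\mu_{2N}(O_{2N})\mid\mathcal F_K]\le N^{-7/12+o(1)}.$$
By Doob's inequality, eventually $\max_{N\le n\le2N}\mu_n(O_n)\le N^{-0.55}$.

By (3.6), eventually every $t\in R\setminus\mathcal E_n$ either lies in $O_n$ or has $\sigma(t)>n$. So (3.1), (3.11) and (3.12) give
$$\sqrt n\,\mu_n(\mathbb R\setminus\mathcal E_n)\le V+O(n^{-1/20}).$$
Conversely, $\mu_n(\mathbb R\setminus\mathcal E_n)\ge\nu_n(\mathbb R)-O(n^{-2})$ by (b) and (d). Together with (3.11), this proves (c). ∎

## 4. Removing the exceptional frequencies

We begin with a version of an interpolation lemma from [LTW].

**Lemma 3.** *Almost surely, for all large $u$ and all $|u'-u|\le u^{-10}$, we have $M(e^{u'})-M(e^u)\ll e^{u/2}$.*

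*Proof.* For $x=2^i$, split $(x,2x]$ into intervals $I$ of length $\asymp x/\log^{10}x$. By (T3) with $r=2$ and the maximal inequality [Bi, Theorem 10.2], the probability that some initial sum of $f$ over $I$ exceeds $\sqrt x$ in modulus is $\ll x^{-2}(\sum_{d\in I}\tau_3(d))^2$. By Cauchy–Schwarz and $\sum_{d\le2x}\tau_3(d)^2\ll x\log^8x$, these probabilities add up to $O(i^{-2})$. ∎

From now on the running index is $n$. Put
$$L=e^n,\quad y=y_n,\quad D=\log^2n,\quad U=DL,\quad T=\lceil e^{11n}\rceil,\quad\mathcal G=[U,3U]\cap T^{-1}\mathbb Z.$$
The intervals $[U,3U]$ cover a half-line, $\log u\sim n$ on the $n$th one, and $|\mathcal G|=e^{O(n)}$. By Lemma 3, it suffices to study $S$ on $\mathcal G$.

Let $\delta=1/1000$, $\eta=n^{-\delta}$, $J=\lceil4D/\eta\rceil$ and $z_j=y^{1+j\eta}$. For $0\le j<J$, let $\mathcal P_j$ be the set of primes in $(z_j,z_{j+1}]$. Let $\mathcal N$ be the set of positive integers all of whose prime factors lie in $(y,z_J]$. Then
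$$\sum_{p\in\mathcal P_j}\frac1p\ll\eta,\qquad\sum_{d\in\mathcal N}\frac{\tau_r(d)}d\ll_rD^r.$$
For real $u_0$, put $I_j=u_0-\log z_j+[-\eta L,\eta L]$. For every $g\ge0$,
$$\sum_j\sum_{p\in\mathcal P_j}\frac1p\int_{I_j}g(v-\log p)\,dv\ll\eta\int g. \tag{4.1}$$
Indeed, $I_j-\log p\subset u_0-2\log z_j+[-2\eta L,\eta L]$, and these intervals have bounded overlap.

Fix a smooth probability density $\beta$ supported in $[0,1]$, and define
$$s_z(v)=\int\beta(w)e^{-w/(2T)}S_z(v-w/T)\,dw.$$
Then $\hat s_z=\mathfrak m\hat S_z$, where $|\mathfrak m|\le1$ and $\mathfrak m(t)=1+O((1+|t|)/T)$. By Lemma 3, eventually $S=s_{z_J}+O(1)$ on $[U,3U]$. By Doob's inequality and (T2), the variable
$$\Xi=\int\Big(\max_{z\le z_J}|s_z|^2+\max_{z\le z_J}|s_z'|^2\Big)dv$$
has mean $O(T^2U)$. So eventually $\Xi\le e^{24n}$.

Call a quantity *negligible* if it is $O(e^{-n^2})$. Below we apply (T1) only with $z\ge z_*:=\exp(L/n^2)$, and to functions of total variation $e^{O(n)}$. All its error terms are therefore negligible.

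For a measurable function $\omega$ with $|\omega|\le1$, let $s_j^\omega$ be the function with Fourier transform $\omega\hat s_{z_j}$. Then $\|s_j^\omega\|_\infty^2\le\mathrm{TV}(|s_j^\omega|^2)\le\Xi$. Define
$$x_j^\omega(u)=\Big(\frac{s_j^\omega(u-\log p)}{\sqrt p}\Big)_{p\in\mathcal P_j},\qquad X_j^\omega(u)=\sum_{p\in\mathcal P_j}\frac{f(p)}{\sqrt p}s_j^\omega(u-\log p),\qquad X^\omega=\sum_jX_j^\omega.$$
If $\omega$ is $\mathcal F_n$-measurable, (T4) applies to $X^\omega(u)$ with sum of squares $\sum_j\|x_j^\omega(u)\|^2$.

Put $E_j(t)=\prod_{y<p\le z_j}e_p(t)$, so that $\hat s_{z_j}=E_j\hat s_y$. By (T3), $\mathbb E|E_j(t)|^{2r}\le D^{O_r(1)}$. Taking $r$ large, we find that eventually
$$\int|E_j|^21_{\{|E_j|^2>n^\delta\}}\,d\mu_n\le n^{-10}.$$
By (T1) and Plancherel, eventually, simultaneously for all $j$, all real $u$ and all $\omega$,
$$\|x_j^\omega(u)\|^2\ll n^\delta\int|\omega|^2d\mu_n+n^{-10}. \tag{4.2}$$

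**Lemma 4.** *Almost surely, $\max_{\mathcal G}|S-X^1|=o(n^{1/4})$.*

*Proof.* By (T2), eventually $|s_{z_*}|\le1$ on $\mathcal G$. For fixed $u$, the difference $s_{z_J}(u)-s_{z_*}(u)-X^1(u)$ is a sum of martingale differences indexed by $z_*<p\le z_J$. Their moduli are at most
$$\begin{cases}p^{-1/2}|s_{p-}(u-\log p)|&(p\le y),\\ p^{-1/2}|(s_{p-}-s_{z_j})(u-\log p)|&(p\in\mathcal P_j),\end{cases}$$
plus a term $O(\|s_{p-}\|_\infty/p)$ from higher prime powers. Here $s_{p-}$ uses only the primes below $p$. The prime power terms have negligible sum of squares.

By (T1), the primes $p\le y$ contribute to the sum of squares at most
$$\frac{n^2}L\int_{U/2}^\infty\max_{z\le y}|s_z(v)|^2dv,$$
up to a negligible error. This has mean $O(n^2e^{-D/4})$, so it is eventually at most $1/n$.

For the other primes, cover $[U,3U]$ by $O(J)$ windows $[u_0,u_0+\eta L]$. Throughout one window, their contribution is at most
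$$\mathcal R=L^{-1}\sum_j\int_{I_j}\Delta_j(v)^2dv,\qquad \Delta_j=\max_{z_j\le z\le z_{j+1}}|s_z-s_{z_j}|,$$
again up to a negligible error. Conditionally on $\mathcal F_n$, Doob's inequality and (T3) give
$$\|\Delta_j(v)^2\|_{(r)}\ll_r\sum_{d\in\mathcal N}\frac{\tau_{2r-1}(d)}d\sum_{p\in\mathcal P_j}\frac{|s_y(v-\log p-\log d)|^2}p.$$
By Minkowski's inequality and (4.1), $\|\mathcal R\|_{(r)}\ll_r\eta D^{2r-1}W_n$. With $r=10^4$, it follows that eventually $\mathcal R\le\eta^{1/2}W_n$ for every window.

The whole sum of squares is thus eventually at most $n^{-1/2-\delta/3}$. Apply (T4) with $\lambda=n^{1/4-\delta/10}$, and take a union bound over $\mathcal G$. ∎

Let $\ell=\exp(-n+n^{1/6})$, and let $\mathcal E_n^+$ be the $\ell$-neighbourhood of $\mathcal E_n$. Define
$$\theta(t)=\min\{1,\ \operatorname{dist}(t,\mathcal E_n)/\ell,\ (n^{10}-|t|)_+\}.$$
This function is even, $\mathcal F_n$-measurable and $\ell^{-1}$-Lipschitz. Eventually $\mu_n(|t|>n^{10}-1)\le n^{-8}$, and Theorem 2 gives $\nu_n(\mathcal E_n^+)\ll n^{-2}$. Hence
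$$\nu_n(\mathbb R)-O(n^{-2})\le\int\theta^2d\nu_n\le\int\theta^2d\mu_n\le\mu_n(\mathbb R\setminus\mathcal E_n).$$
By Theorem 2(c),
$$\sqrt n\int\theta^2d\mu_n\to V,\qquad\int\theta^2\,d(\mu_n-\nu_n)\ll n^{-0.55}. \tag{4.3}$$

**Lemma 5.** *Almost surely, $\max_{\mathcal G}|S-X^\theta|=o(n^{1/4})$.*

*Proof.* By Lemma 4, it suffices to bound $X^{1-\theta}$. Partition $\mathcal E_n^+$ into at most $n^{0.67}$ sets $C_i$, each of diameter at most $3\ell$. Write $1-\theta=\omega_\infty+\sum_i\omega_i$, where $\omega_i=(1-\theta)1_{C_i}$.

The function $\omega_\infty$ vanishes for $|t|\le n^{10}-1$. By (4.2), its sum of squares is at most $n^{-7}$. By (T4), eventually $|X^{\omega_\infty}|\le1$ on $\mathcal G$.

For $\omega_i$, the sum of squares is at most $w_i=n^{3\delta}\mu_n(C_i)+n^{-9}$. Put $m=n^{1/6}$, and take only $\lceil e^{2m}\rceil$ equally spaced points of $[U,3U]$. By (T4) conditional on $\mathcal F_n$, eventually $|X^{\omega_i}|\le4\sqrt{mw_i}$ at all these points, for all $i$.

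To interpolate, note that $\mathbb E\|X^1\|_2^2\le\mathbb E\|s_{z_J}\|_2^2\ll U$ by orthogonality. So eventually $\|X^1\|_2\le n\sqrt L$. Fix $t_i\in C_i$. Since $\widehat{X^{\omega_i}}=\omega_i\widehat{X^1}$, Cauchy–Schwarz shows that the derivative of $e^{-it_iu}X^{\omega_i}(u)$ is $O(\ell^{3/2}n\sqrt L)$. Between consecutive points, $|X^{\omega_i}|$ therefore varies by $O(Dne^{-m/2})$. Summing over $i$,
$$\sum_i\sup_{[U,3U]}|X^{\omega_i}|\ll\Big(mn^{0.67}\sum_iw_i\Big)^{1/2}+1\ll n^{1/5},$$
because $\sum_iw_i\le n^{-1/2+3\delta+o(1)}$. ∎

## 5. The variance of the main term

Write $a_j=s_j^\theta$, $a=a_0$ and $x_j=x_j^\theta$. Then
$$a_j(v)=\sum_{d\in\mathcal N,\ P(d)\le z_j}\frac{f(d)}{\sqrt d}\,a(v-\log d).$$
In the Rademacher model these functions are real, since $\theta$ is even. Put
$$Q_j(u)=\|x_j(u)\|^2,\qquad q_j(u)=\mathbb E[Q_j(u)\mid\mathcal F_n].$$

**Lemma 6.** *Almost surely, uniformly for $u\in[U,3U]$ and $j<J$, as $n\to\infty$,*
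$$\sum_jq_j(u)=\frac{V+o(1)}{\sqrt n},\qquad Q_j(u)=q_j(u)+O(n^{-0.7}).$$

*Proof.* **Localization.** We first show that eventually
$$L^{-1}\int_{|v|>U/2}|a(v)|^2dv\le n^{-5}. \tag{5.1}$$
Let $\Theta$ be the Fourier multiplier operator with symbol $\theta$, so that $a=\Theta s_y$. Let $\alpha$ be the norm of $1_{|v|>U/2}\,\Theta\,1_{|v|\le U/4}$ on $L^2$. The commutator of $\Theta$ with multiplication by $v$ has norm at most $\|\theta'\|_\infty\le1/\ell$. Therefore $\alpha U/2\le\alpha U/4+1/\ell$, which gives $\alpha\le e^{-n^{1/6}}$.

Also, $s_y$ vanishes on the negative axis, and by (T2) eventually $L^{-1}\int_{U/4}^\infty|s_y|^2\le n^{-6}$. These facts prove (5.1).

**The mean.** By orthogonality,
$$\sum_jq_j(u)=\sum_{d\in\mathcal D}\frac{|a(u-\log d)|^2}d.$$
Here $\mathcal D$ consists of the integers $d=pd'\in\mathcal N$ with $f(d)\neq0$ such that $p\in\mathcal P_j$ and $P(d')\le z_j$ for some $j$.

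Every other $d\in\mathcal N\setminus\{1\}$ has the form $pp'd'$, with $p,p'$ in the same block and $d'\in\mathcal N$. Applying (T1) to $p'$ and then (4.1), we see that such integers would contribute $O(\eta DW_n)=o(n^{-1/2})$. So we may sum over all of $\mathcal N\setminus\{1\}$.

Next write $d=pd'$ and apply (T1) to $p$. By (5.1), the terms with $|u-\log d|>U/2$ contribute $O(Dn^{-5})$.

Since $z_J\ge e^{4U}$, the remaining $d$ are exactly the integers with $|u-\log d|\le U/2$ and no prime factor $\le y$. Split this range of $\log d$ into intervals of length $\asymp n^{-20}$. By the sieve estimate in (T2), the sum of $1/d$ over each interval is $(1+o(1))c_n$ times its length. Moreover, $\mathrm{TV}(|a|^2)\le2n^{10}\|a\|_2^2$, since $\hat a$ is supported in $[-n^{10},n^{10}]$. Using (5.1) again,
$$\sum_jq_j(u)=(1+o(1))c_n\|a\|_2^2+o(n^{-1/2}).$$
Finally, $c_n\|a\|_2^2=\int|\theta\mathfrak m|^2d\mu_n$, so (4.3) proves the first assertion.

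**Concentration.** Fix $j$, condition on $\mathcal F_n$, and let $Z(v)=L^{-1}\int_{-\infty}^v|a_j|^2$. Changing $f(p)$, for $y<p\le z_j$, multiplies $\hat a_j(t)$ by $1+wp^{-1/2-it}+O(1/p)$ with $|w|\le2$. By Plancherel, it changes $Z(v)$ by
$$\ll p^{-1/2}|\hat g(\log p)|+Z(\infty)/p,\qquad g=L^{-1}\hat a_j\,\overline{\widehat{a_j1_{(-\infty,v]}}}.$$
The function $g$ is supported in $[-n^{10},n^{10}]$, so (2.1) gives
$$\Gamma\ll L^{-2}\|\hat a_j\|_\infty^2\,Z(\infty)+Z(\infty)^2/y. \tag{5.2}$$

Fix $r=1000$. By Minkowski's inequality and (T3), $\|Z(\infty)\|_{(r)}\le D^{O(1)}W_n$. By (T3), we also have $\|E_j'(t)\|_{(2r)}\le LD^{O(1)}$. Hence $\mathbb E\sup_I|E_j|^{2r}\le D^{O(1)}$ for every cell $I$ of level $n$.

Now $L^{-2}|\hat a_j|^2\ll\theta^2e^{-n}\rho_n|E_j|^2$. Summing over cells and using Theorem 2(b), we obtain
$$\mathbb E\big[(L^{-2}\|\hat a_j\|_\infty^2)^r\mid\mathcal F_n\big]\le D^{O(1)}n^{-(r-1)}\Sigma_n.$$
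By (5.2), (T5) and Theorem 2(a), $\|Z(v)-\bar Z(v)\|_{(r)}\le n^{-0.74}$, where $\bar Z=\mathbb E[Z\mid\mathcal F_n]$. So for each $v\in\mathbb R\cup\{\infty\}$, a deviation larger than $n^{-0.7}$ has conditional probability at most $n^{-40}$.

The function $\bar Z$ is continuous, nondecreasing and at most $1$. Apply the last bound at $n+1$ points, including $\pm\infty$, between which $\bar Z$ increases by at most $1/n$. By monotonicity, eventually $\sup_v|Z-\bar Z|\le2n^{-0.7}$ for all $j$.

By (T1), up to a negligible error,
$$Q_j(u)-q_j(u)=\int_{u-\log z_{j+1}}^{u-\log z_j}\frac L{u-v}\,d(Z-\bar Z)(v).$$
The weight is monotone and at most $1$. Integration by parts finishes the proof. ∎

## 6. Proof of Theorem 1

The convergence (1.3) and the finiteness of $V$ are contained in Theorem 2.

### The upper bound

Let $\mathcal G'=[U,3U]\cap n^{-20}\mathbb Z$, so that $|\mathcal G'|=e^{(1+o(1))n}$. For $u\in\mathcal G$, let $u'$ be a nearest point of $\mathcal G'$. Then
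$$X^\theta(u)-X^\theta(u')=X^\omega(u'),\qquad \omega(t)=\theta(t)(e^{it(u-u')}-1),$$
and $|\omega|\le n^{-10}$. By (4.2) and (T4), eventually all these differences have modulus at most $1$.

Fix rationals $w,\varepsilon>0$ and a complex number $\zeta$ of modulus $1$. By (T4), the probability that some $u\in\mathcal G'$ satisfies both
$$\operatorname{Re}(\zeta X^\theta(u))\ge\sqrt{(1+\varepsilon)\kappa w}\;n^{1/4}\qquad\text{and}\qquad\sum_jQ_j(u)\le w/\sqrt n$$
is at most $|\mathcal G'|e^{-(1+\varepsilon)n}$, which is summable. On $\{V<w\}$, the second condition eventually holds for every $u$, by Lemma 6. Let $\zeta$ run through finer and finer finite nets of the circle. Lemmas 3 and 5 then give, almost surely,
$$\limsup_{n\to\infty}\ n^{-1/4}\sup_{[U,3U]}|S|\le\sqrt{\kappa V}. \tag{6.1}$$

### Positivity of $V$

Suppose that $\mathbb P(V=0)>0$. By (6.1) and Egorov's theorem, there is a deterministic positive function $\epsilon(x)\to0$ such that, with positive probability, $|M(x)|\le\epsilon(x)\sqrt x(\log\log x)^{1/4}$ for all large $x$. This contradicts (1.1). Hence $V>0$ almost surely.

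### The lower bound

Fix $\zeta\in\mathbb U$ and $0<\varepsilon<1/2$.

**Candidate points.** The interval $[U,3U]$ contains $e^{(1-o(1))n}$ multiples of $\lceil e^{\sqrt n}\rceil$, and they all lie in $\mathcal G$. On these points, the vector $(\lfloor nq_j(u)\rfloor)_j$ takes at most $(n+1)^J=e^{o(n)}$ values. By Lemma 6, we can choose an $\mathcal F_n$-measurable set $\mathcal U$ of these points, and $\mathcal F_n$-measurable numbers $q_j\ge0$, such that eventually
$$|\mathcal U|\ge e^{(1-\varepsilon/2)n},\qquad Q_j(u)=q_j+O(n^{-0.7})\quad(u\in\mathcal U). \tag{6.2}$$

Call $j$ *active* if $q_j\ge n^{-0.51}$. The inactive blocks have total sum of squares at most $n^{-0.508}$. By (T4), their total contribution to $X^\theta(u)$ is eventually at most $n^{0.248}$ in modulus, for all $u\in\mathcal U$. Also,
$$q:=\sum_{j\text{ active}}q_j=(V+o(1))/\sqrt n.$$

**Correlations.** For a given $j$, call distinct $u,u'\in\mathcal U$ *linked* if $|\langle x_j(u),x_j(u')\rangle|>n^{-0.52}$. We claim that eventually each point is linked to fewer than $n$ others.

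Suppose that $u$ is linked to $u_1,\dots,u_n$. Choose unimodular $\gamma_i$ so that the inner product of $n^{-1}\sum_i\gamma_ix_j(u_i)$ with $x_j(u)$ exceeds $n^{-0.52}$. This average equals $x_j^{\theta\Pi}(0)$, where $\Pi(t)=n^{-1}\sum_i\gamma_ie^{itu_i}$. By Theorem 2(d) and (4.3),
$$\int|\theta\Pi|^2d\mu_n\le\int|\Pi|^2d\nu_n+\int\theta^2d(\mu_n-\nu_n)\le\frac{W_n}n+n^{-3}+O(n^{-0.55}).$$
So (4.2) gives $\|x_j^{\theta\Pi}(0)\|^2\ll n^{-0.549}$. Since $\|x_j(u)\|^2\le n^{-1/2+o(1)}$, the inner product is at most $n^{-0.524}$. This contradiction proves the claim.

**One block.** For active $j$, put
$$N_j=\lceil\exp((1-\varepsilon)nq_j/q)\rceil,$$
so that eventually $n^{0.9}\le\log N_j\le n$. Condition on the $f(p)$ with $p\le z_j$. This determines the vectors $x_j(u)$, and we may assume (6.2) and the claim above for this $j$.

Let $\mathcal A\subset\mathcal U$ consist of $N_j$ pairwise unlinked points. We show that, with conditional probability at least $1-n^{-3}$, some $u\in\mathcal A$ satisfies
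$$\operatorname{Re}(\zeta X_j^\theta(u))\ge(1-\varepsilon)\sqrt{\kappa q_j\log N_j}. \tag{6.3}$$

The variables $\xi_u=\operatorname{Re}(\zeta X_j^\theta(u))/\sqrt{\kappa q_j/2}$ have covariances $\operatorname{Re}\langle x_j(u),x_j(u')\rangle/q_j$. Their variances are therefore $1+o(1)$, and their other covariances are $O(n^{-0.01})$.

First suppose that the $f(p)$, $p\in\mathcal P_j$, are replaced by standard Gaussians, real or complex according to the model. The Sudakov–Fernique inequality gives $\mathbb E\max\xi_u\ge(1-o(1))\sqrt{2\log N_j}$. Put $\lambda=(1-\varepsilon)\sqrt{2\log N_j}$. By Gaussian concentration, $\max\xi_u\ge\lambda+2$ outside an event of probability $\exp(-c\varepsilon^2n^{0.9})$.

To undo the replacement, apply Lindeberg's method to the function
$$\chi\Big(\lambda+2-\frac1n\log\sum_{u\in\mathcal A}e^{n\xi_u}\Big).$$
It equals $1$ when $\max\xi_u\le\lambda$, and $0$ when $\max\xi_u\ge\lambda+2$. Its third derivative in a direction $\mathbf v$ is $O(n^2\max_u|v_u|^3)$. The coefficient of $f(p)$ in each $\xi_u$ has modulus at most $p^{-1/2}e^{O(n)}$, and the first two moments match. The total replacement error is at most $e^{O(n)}\sum_{p>y}p^{-3/2}$, which is negligible. This proves (6.3).

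**Selection.** Start with $\mathcal V=\mathcal U$, and treat the active blocks in increasing order. At block $j$, choose greedily at least $|\mathcal V|/n$ pairwise unlinked points of $\mathcal V$. From them form $\lfloor|\mathcal V|/(nN_j)\rfloor$ disjoint groups of size $N_j$. These choices depend only on the primes up to $z_j$.

By Markov's inequality, with conditional probability at least $1-2n^{-3}$, at least half of the groups contain a point satisfying (6.3). Keep one such point from each of these groups, and call the new set $\mathcal V$. Provided that $|\mathcal V|\ge nN_j$ beforehand, this step divides $|\mathcal V|$ by at most $4nN_j$.

Since
$$\prod_{j\text{ active}}4nN_j\le(8n)^Je^{(1-\varepsilon)n}\le|\mathcal U|,$$
we never run out of points. The total failure probability is at most $2Jn^{-3}$, which is summable. So eventually a single $u\in\mathcal U$ satisfies (6.3) for every active $j$. For this point,
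$$\sum_{j\text{ active}}\operatorname{Re}(\zeta X_j^\theta(u))\ge(1-\varepsilon)^{3/2}\sqrt{\frac{\kappa n}q}\sum_{j\text{ active}}q_j=(1-\varepsilon)^{3/2}\sqrt{\kappa nq}.$$
Add the inactive blocks, apply Lemma 5, and let $\varepsilon\to0$. Almost surely,
$$\liminf_{n\to\infty}\ n^{-1/4}\sup_{[U,3U]}\operatorname{Re}(\zeta S)\ge\sqrt{\kappa V}. \tag{6.4}$$

This holds simultaneously for a countable dense set of $\zeta\in\mathbb U$, and hence, by (6.1), for all $\zeta\in\mathbb U$. The intervals $[U,3U]$ cover a half-line, and $\log u\sim n$ on the $n$th one. Thus (6.1) and (6.4) give (1.4) and (1.5). ∎

## References

[AFM] M. Aymone, S. Frómeta, R. Misturini, *Law of the iterated logarithm for a random Dirichlet series*, Electron. Commun. Probab. 25 (2020).

[AS] E. Aïdékon, Z. Shi, *The Seneta–Heyde scaling for the branching random walk*, Ann. Probab. 42 (2014).

[BBLM] S. Boucheron, O. Bousquet, G. Lugosi, P. Massart, *Moment inequalities for functions of independent random variables*, Ann. Probab. 33 (2005).

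[Bi] P. Billingsley, *Convergence of Probability Measures*, 2nd ed., Wiley, 1999.

[BI] D. Buraczewski, A. Iksanov, *A self-normalized law of the iterated logarithm for Rademacher random multiplicative functions*, arXiv:2610.40605.

[BM] P. Boutaud, P. Maillard, *A revisited proof of the Seneta–Heyde norming for branching random walks under optimal assumptions*, Electron. J. Probab. 24 (2019).

[Ca] R. Caich, *Almost sure upper bound for random multiplicative functions*, preprint, 2023.

[DPC] B. Durkan, A. Pearce-Crump, *A sharp almost sure upper bound for partial sums of random multiplicative functions*, arXiv:2607.29429.

[Er] P. Erdős, *Some unsolved problems*, Magyar Tud. Akad. Mat. Kutató Int. Közl. 6 (1961).

[GW] O. Gorodetsky, M. D. Wong, *On the limiting distribution of sums of random multiplicative functions*, arXiv:2508.12956.

[H1] A. J. Harper, *Moments of random multiplicative functions, I*, Forum Math. Pi 8 (2020).

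[H2] A. J. Harper, *Almost sure large fluctuations of random multiplicative functions*, Int. Math. Res. Not. (2023); arXiv:2012.15809.

[H3] A. J. Harper, *Moments of random multiplicative functions, II*, Algebra Number Theory 13 (2019).

[HR] H. Halberstam, H.-E. Richert, *Sieve Methods*, Academic Press, 1974.

[LTW] Y.-K. Lau, G. Tenenbaum, J. Wu, *On mean values of random multiplicative functions*, Proc. Amer. Math. Soc. 141 (2013).

[Te] G. Tenenbaum, *Introduction to Analytic and Probabilistic Number Theory*, 3rd ed., AMS, 2015.

[Ve] W. Verreault, *Almost sure upper bound for sums of random multiplicative functions and critical chaos*, arXiv:2608.21354.

[Wi] A. Wintner, *Random factorizations and Riemann's hypothesis*, Duke Math. J. 11 (1944).
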